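# Follow-the-leader in any dimension: deterministic particle and nonlocal limits of scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Kruzhkov entropy solution of $\partial_t\rho+\operatorname{div}(\rho V(\rho))=0$, in every space dimension, from a system of ordinary differential equations for identical particles of fixed mass. The velocity law is any Lipschitz map, and shocks and vacuum are allowed. For sampled initial positions, polynomially many particles suffice and the error decays like a power of their number. We also prove the inviscid nonlocal-to-local limit for the associated continuum model in every dimension, with the optimal rate $\varepsilon^{1/2}$.

## 1. The problem and previous results

Consider
$$\partial_t\rho+\operatorname{div}f(\rho)=0,\qquad f(\rho)=\rho V(\rho),\qquad \rho(0)=\rho_0. \tag{1}$$
This equation describes individuals whose velocity depends on the local density. Can its entropy solution be obtained from a deterministic system of such individuals?

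**Particles in one dimension.** Di Francesco and Rosini [1] proved convergence of the follow-the-leader system for monotone $V$. Di Francesco, Fagioli and Radici [2] treated nonlocal forces. Marconi, Radici and Stra [3] obtained convergence rates, and Di Francesco [4] recently removed the monotonicity of $V$. All these schemes rely on the ordering of particles on a line.

**Particles in several dimensions.** Rezakhanlou [5] obtained entropy solutions from stochastic lattice gases. Ben Moussa and Vila [6] obtained them from particles that follow a prescribed field and exchange mass. For other equations, deterministic particles of fixed mass are known to converge under polynomial scaling when the limit is smooth [7, 8].

**The nonlocal-to-local limit.** The continuum version of the question asks whether nonlocal continuity equations converge to (1) as the interaction range $\varepsilon$ tends to zero [9]. Colombo, Crippa and Spinolo [10] showed that this fails in general, and proved convergence when viscosity is added. Without viscosity, the strongest results are one-dimensional. They include the rate $\varepsilon^{1/2}$ for convex one-sided kernels [11], and weak convergence for general velocities and monotone one-sided kernels, proved by Keimer and Pflug [12]. Models that average the velocity, as ours does, were studied on the line in [13].

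**What is new.** To our knowledge, neither the deterministic fixed-mass particle limit nor the inviscid nonlocal-to-local limit was known for general entropy solutions of (1) when $d\ge2$. We prove both for an explicit class of models.

The starting point is the key idea of [2]. There the velocity is split into a part pushing right and a part pushing left, and *each part is slowed by the density on the side towards which it pushes*. This gives the Kruzhkov entropy production a sign. We apply the same rule to every direction on the sphere.

The maximum principle and BV bound of [2] are then unavailable. We replace them by a phase-space argument. Upwinding makes density oscillations expand volume in the $N$-particle configuration space, and that space has finite volume.

## 2. The model and the results

We work on $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\geq1$, and on a fixed time interval $[0,T]$. Functions and measures on $\mathbb T$ are extended periodically, and convolutions are taken on $\mathbb R^d$. Let $V:[0,\infty)\to\mathbb R^d$ be Lipschitz, and let $\rho_0$ be a probability density with $M=\|\rho_0\|_\infty<\infty$.

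Any locally Lipschitz flux with bounded periodic data reduces to this setting, by an affine change of the unknown that makes it bounded away from zero. Compactly supported data on $\mathbb R^d$ reduce to periodic data by finite speed of propagation and rescaling.

**Directional splitting.** Let $d\omega$ be the uniform probability measure on $\mathbb S^{d-1}$. Choose Lipschitz functions $v_\omega:[0,\infty)\to\mathbb R$, measurable in $\omega$ and with $v_\omega(0)$ bounded, such that
$$V(a)=\int\omega\,v_\omega(a)\,d\omega,\qquad -\Lambda\le v_\omega'\le-\lambda\mathbf 1_\Gamma(\omega). \tag{2}$$
Here $\lambda,\Lambda>0$, and $\Gamma\subset\mathbb S^{d-1}$ has positive measure. Such a splitting always exists:
$$v_\omega(a)=d\,\omega\cdot V(a)-(1+d\operatorname{Lip}V)\,a .$$
For a crowd with $V(a)=v(a)\mathbf e$ and $v'\leq-\lambda$, one may instead take $v_\omega$ proportional to $\mathbf 1_\Gamma(\omega)v$, where $\Gamma$ is a cone of vision around $\mathbf e$.

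**Looking ahead.** Fix $\alpha\in(\frac12,1)$ and $\gamma\in C^1((0,1])$ with
$$\gamma(1)=0,\qquad\int_0^1\gamma=1,\qquad-\gamma'(s)\asymp s^{-1-\alpha}.$$
An example is $\gamma(s)=\frac12(s^{-2/3}-1)$. For $0<\varepsilon\le\frac12$, define
$$U[n](x)=\int\!\!\int_0^1\omega\,v_\omega\big(n(x+\varepsilon s\omega)\big)\,\gamma(s)\,ds\,d\omega .$$

**Particles.** Let $\phi$ be the Bessel kernel with $\hat\phi(\xi)=(1+|\xi|^2)^{-d-2}$. It is an even $C^2$ probability density that decays exponentially together with its first two derivatives. Put $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$, where $0<\delta\le\varepsilon/2$. The particle system is
$$\dot x_i=(\phi_\delta*U[n])(x_i),\qquad n=\phi_\delta*\mu,\qquad\mu=\frac1N\sum_{j=1}^N\delta_{x_j}. \tag{3}$$
Its right-hand side is Lipschitz on $\mathbb T^N$, so it has a unique global flow. The symmetric double mollification is as in blob methods [14].

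Let $\rho$ be the entropy solution of (1), and let $W_1$ be the 1-Wasserstein distance. Set
$$\mathcal E=\sup_{t\le T}W_1(\mu(t),\rho(t))+\|n-\rho\|_{L^1((0,T)\times\mathbb T)} .$$
Constants, including those implicit in $\lesssim$, may depend on $d,T,v,\gamma,\rho_0$. They never depend on $N,\varepsilon,\delta$ or on the auxiliary parameters introduced below.

**Theorem 1 (particle limit).**

**(a)** Let $N\to\infty$ with $\varepsilon\to0$, $\delta/\varepsilon\to0$ and $N\delta^{d+1}\ge1$. Suppose the initial configuration has a probability density $F^N$ on $\mathbb T^N$ such that
$$\sup_N\frac1N\int F^N\log F^N<\infty,\qquad\mathbb E\|n(0)-\rho_0\|_1\to0 .$$
Then $\mathbb E\,\mathcal E\to0$. Both hypotheses hold for independent initial positions with law $\rho_0$.

**(b)** Let $\rho_0\in BV$. There is $\theta>0$ such that, for independent initial positions with law $\rho_0$ and $N\delta^{d+1}\ge1$,
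$$\mathbb E\,\mathcal E\le C\big(\varepsilon^{1/2}+(\delta/\varepsilon)^\theta\big).$$
In particular, $\delta=N^{-1/(d+1)}$ and $\varepsilon=\delta^{1/2}$ give an error bounded by a negative power of $N$.

**(c)** Let $\rho_0\in BV$. For every $N$ and every initial configuration,
$$\sup_{t\le T}W_1(\mu(t),\rho(t))\le C\big(\varepsilon^{1/2}+(\delta/\varepsilon)^\theta\big)+e^{C\delta^{-d-1}}W_1(\mu(0),\rho_0).$$

Part (a) covers every interaction range $N^{-1/(d+1)}\ll\varepsilon\ll1$. Randomness enters only through the initial positions, and it excludes very few of them. Indeed, fix $b>0$ and $s_N\to0$, and let $G_N$ be the set of initial configurations with $\|n(0)-\rho_0\|_1\le s_N$ but $\mathcal E\ge b$. Then $|G_N|^{1/N}\to0$, since otherwise the uniform laws on $G_N$ would contradict (a) along a subsequence. Part (c) gives convergence with no exceptional set when $\varepsilon$ and $\delta$ decay logarithmically.

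**Theorem 2 (nonlocal-to-local limit).** For each $\varepsilon$, the problem
$$\partial_tn+\operatorname{div}(n\,U[n])=0,\qquad n(0)=\rho_0 \tag{4}$$
has a nonnegative distributional solution $n^\varepsilon\in L^2(0,T;H^{\alpha/2}(\mathbb T))$. Every family of such solutions, taken weakly continuous in time, satisfies
$$\sup_{t\le T}\|n^\varepsilon(t)-\rho(t)\|_1\to0\qquad(\varepsilon\to0).$$
If $\rho_0\in BV$, this error is at most $C\varepsilon^{1/2}$. The exponent $1/2$ cannot be improved in general.

The interaction in (3) involves many neighbours, and the integrable singularity of $\gamma$ is used in the proofs. We make no claim about nearest-neighbour rules, bounded kernels, or the best value of $\theta$.

We use the following standard facts about $\rho$ [15]. It lies in $C([0,T];L^1)$, has mass one, and takes values in $[0,M]$. Extend $f$ to negative arguments as a Lipschitz function. Then, for every $a\in\mathbb R$,
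$$\partial_t(\rho-a)_++\operatorname{div}\big(f(\rho)-f(\rho\wedge a)\big)\le0. \tag{5}$$
Finally, write $\Delta_hg=g(\cdot+h)-g$ and $m(r)=\sup_{|h|\le r}\|\Delta_h\rho_0\|_1$. Then $\|\Delta_h\rho(t)\|_1\le m(|h|)$. The modulus $m$ is subadditive and tends to zero at zero, and $m(r)\lesssim r$ if $\rho_0\in BV$.

## 3. The upwind identity

Sections 3–5 treat (3) and (4) together. We allow $\delta=0$, with $\phi_0$ the Dirac mass. A *solution* is a weakly continuous curve $\mu$ of probability measures such that
$$\partial_t\mu+\operatorname{div}(u\mu)=0,\qquad u=\phi_\delta*U[n],\qquad n=\phi_\delta*\mu\in L^2((0,T)\times\mathbb T).$$

Let $k$ and $\nu$ be the images of $\gamma(s)\,ds\,d\omega$ and $-\varepsilon^{-1}\gamma'(s)\,ds\,d\omega$ under the map $(s,\omega)\mapsto h=\varepsilon s\omega$. Inside integrals over $h$, we write $\omega=h/|h|$. With $r=|h|\in(0,\varepsilon)$,
$$\nu(dh)\asymp\varepsilon^{\alpha-1}r^{-1-\alpha}\,dr\,d\omega,\qquad k\lesssim\varepsilon\nu. \tag{6}$$
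Both $k$ and $|h|\nu$ are probability measures with angular marginal $d\omega$.

For a family $g=(g_\omega)$ bounded in $L^1(\mathbb T)$, put
$$\mathcal Kg(x)=\int\omega\,g_\omega(x+h)\,k(dh).$$
Thus $U[n]=\mathcal K(v_\omega(n))$. Integration by parts in $s$ gives, for Lipschitz $\varphi$,
$$-\int\nabla\varphi\cdot\mathcal Kg\,dx=\iint g_\omega\,\Delta_{-h}\varphi\,dx\,\nu(dh). \tag{7}$$
In particular, for Lipschitz $g\ge0$,
$$-\int\nabla g\cdot U[g]\,dx=\int B_h(g)\,\nu(dh),\qquad B_h(g):=\int g\,\Delta_h\big(v_\omega(g)\big)\,dx. \tag{8}$$
For any nonnegative $g\in L^2$, the function $\Delta_h\int_0^gzv_\omega'(z)\,dz$ has integral zero. Hence
$$B_h(g)=\int\!\!\int_{g(x)}^{g(x+h)}(g(x)-z)\,v_\omega'(z)\,dz\,dx,$$
and (2) gives
$$\tfrac\lambda2\mathbf 1_\Gamma(\omega)\|\Delta_hg\|_2^2\le B_h(g)\le\tfrac\Lambda2\|\Delta_hg\|_2^2. \tag{9}$$

We measure oscillation at scale $r$ by
$$[g]_r^2=\sum_{\xi\in2\pi\mathbb Z^d}\min(1,r|\xi|)^2|\hat g(\xi)|^2\asymp r^{-d}\int_{|h|<r}\|\Delta_hg\|_2^2\,dh .$$
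The seminorm $[g]_r$ is nondecreasing in $r$, and $[g]_r/r$ is nonincreasing. If $F$ is Lipschitz and $\psi$ is a probability kernel with first moment $O(r)$, then
$$\|\Delta_hg\|_2\lesssim\Big(1+\frac{|h|}r\Big)[g]_r,\qquad\|g-\psi*g\|_2\lesssim[g]_r,\qquad[F(g)]_r\lesssim\operatorname{Lip}(F)\,[g]_r. \tag{10}$$

For a solution, define
$$e(r)=\varepsilon^{\alpha-1}r^{-\alpha}\int_0^T[n]_r^2\,dt,\qquad D(\ell)=\int_0^\ell e(r)\frac{dr}r,\qquad A(\ell)=\int_\ell^\varepsilon\Big(\frac\ell r\Big)^{\alpha/2}e(r)\frac{dr}r .$$
Here $D(\ell)$ measures the dissipation below scale $\ell$. The quantity $A(\ell)$ will bound the errors made by averaging at scale $\ell$. Monotonicity of $[n]_r$ and Fubini's theorem give
$$e(\ell)\lesssim A(\ell)\quad(\ell\le\varepsilon/2),\qquad\int_0^\varepsilon A(\ell)\frac{d\ell}\ell=\frac2\alpha D(\varepsilon). \tag{11}$$

**Lemma 3.** For $\ell\le\varepsilon$,
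$$D(\ell)\lesssim\int_0^T\!\!\int_{|h|<\ell}B_h(n)\,\nu(dh)\,dt .$$

*Proof.* For $b>0$, restricting to $r<\min(\ell,1/b)$ gives
$$\int_0^\ell|e^{irb}-1|^2\frac{dr}{r^{1+\alpha}}\gtrsim\min(b^2\ell^{2-\alpha},b^\alpha)\asymp\int_0^\ell\min(1,rb)^2\frac{dr}{r^{1+\alpha}} .$$
For each $\xi\neq0$, we have $|\omega\cdot\xi|\gtrsim|\xi|$ on at least half of $\Gamma$, with a constant independent of $\xi$. Take $b=|\omega\cdot\xi|$ and use (6), (9) and Parseval's identity. ∎

## 4. The averaged equation

Let $\chi$ be the probability density proportional to $e^{-\sqrt{1+|x|^2}}$, and put $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. Fix $\ell>0$ with $\delta\le\ell\le\varepsilon/2$, and set
$$\psi=\chi_\ell*\phi_\delta,\qquad w=\psi*\mu=\chi_\ell*n .$$
The function $w$ is positive, smooth in $x$ and absolutely continuous in $t$. Since $|\partial^\beta\chi|\le C_\beta\chi$ and $|\nabla\chi|\le\chi$,
$$|\partial^\beta\psi|\le C_\beta\ell^{-|\beta|}\psi,\qquad|\nabla w|\le w/\ell. \tag{12}$$
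The second bound is what allows us to handle vacuum.

**Lemma 4.** There are $g=(g_\omega)$ and $\tau$ such that
$$\partial_tw+\operatorname{div}\big(wU[w]+w\,\mathcal Kg+\tau\big)=0, \tag{13}$$
and
$$\sup_\omega\|g_\omega\|_2+\|n-w\|_2\lesssim[n]_\ell, \tag{14}$$
$$\int_0^T[n]_\ell\Big(\int\|\Delta_hw\|_2\,\nu(dh)+\int_{|h|>\ell}\|\Delta_hn\|_2\,\nu(dh)\Big)dt\lesssim A(\ell), \tag{15}$$
$$\int_0^T\|\tau\|_1\,dt\lesssim\ell A(\ell). \tag{16}$$

*Proof.* Put
$$\bar u=\psi*u,\qquad\tau=\psi*(u\mu)-w\bar u,\qquad g_\omega=\psi*\phi_\delta*v_\omega(n)-v_\omega(w).$$
Then $\bar u=U[w]+\mathcal Kg$, which gives (13). Estimate (14) follows from (10).

*Proof of (15).* We have $\nabla w=\int\nabla\chi_\ell(z)\Delta_{-z}n\,dz$, so $\|\Delta_hw\|_2\lesssim|h|\ell^{-1}[n]_\ell$. By (6), the region $|h|\le\ell$ contributes $O(e(\ell))$.

For $|h|>\ell$, use $\|\Delta_hw\|_2\le\|\Delta_hn\|_2\lesssim[n]_{|h|}$. By Cauchy–Schwarz in time, this region contributes at most a constant times
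$$\int_\ell^\varepsilon(\ell/r)^{\alpha/2}\sqrt{e(\ell)e(r)}\,\frac{dr}r\lesssim e(\ell)+A(\ell).$$
Now apply (11).

*Proof of (16).* We first prove a version for measures of the Constantin–E–Titi commutator estimate [16]:
$$\|\tau\|_1\lesssim[n]_\ell\,[U]_\ell,\qquad U=U[n]. \tag{17}$$
Let $\mathsf L=(1-\delta^2\sum_j\partial_j^2)^{d+2}$, so that $\mu=\mathsf Ln$ and $\mathsf L1=1$. Since $\int\psi(x-y)(u(y)-\bar u(x))\,dy=0$,
$$\tau(x)=\int_{\mathbb R^d}\big(n(y)-n(x)\big)\,\mathsf L_y\big[\psi(x-y)(u(y)-\bar u(x))\big]\,dy .$$
The integration by parts is valid because $u\in H^{2d+4}$ when $\delta>0$, while $\mathsf L$ is the identity when $\delta=0$. Leibniz's rule, (12) and $\delta\le\ell$ give
$$|\tau(x)|\lesssim\int\psi(z)|\Delta_zn(x)|\Big(|u(x+z)-\bar u(x)|+\sum_{1\le|\beta|\le2d+4}\delta^{|\beta|}|\partial^\beta u(x+z)|\Big)dz,$$
where the sum is absent if $\delta=0$.

For these $\beta$, we have $(\delta|\xi|)^{|\beta|}\hat\phi(\delta\xi)\le\min(1,\delta|\xi|)$, so $\delta^{|\beta|}\|\partial^\beta u\|_2\le[U]_\ell$. By (10), the bracket has $L^2_x$ norm $\lesssim(1+|z|/\ell)[U]_\ell$. Cauchy–Schwarz and $\int\psi(z)(1+|z|/\ell)^2dz\lesssim1$ prove (17).

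Next we estimate $U$ by velocity averaging, as in [17]. Splitting the integral at $s=1/|b|$ and integrating the outer part by parts gives
$$\Big|\int_0^1e^{isb}\gamma(s)\,ds\Big|\lesssim\min(1,|b|^{\alpha-1}).$$
Since $\alpha>\frac12$, the integral $\int|\omega_1|^{2\alpha-2}d\omega$ is finite. Cauchy–Schwarz in $\omega$ therefore yields
$$|\hat U(\xi)|^2\lesssim\min\big(1,(\varepsilon|\xi|)^{2\alpha-2}\big)\int|\widehat{v_\omega(n)}(\xi)|^2\,d\omega .$$
We also have
$$\min(1,\ell|\xi|)^2\min\big(1,(\varepsilon|\xi|)^{2\alpha-2}\big)\lesssim\varepsilon^{2\alpha-2}\ell^2\int_\ell^\varepsilon\min(1,r|\xi|)^2r^{-2\alpha}\frac{dr}r .$$
To check this, integrate only over $[r_0,2r_0]$, where $r_0$ is the point of $[\ell,\varepsilon/2]$ nearest to $1/|\xi|$.

Sum over $\xi$ and use $[v_\omega(n)]_r\lesssim[n]_r$. This gives the first estimate below, and (11) gives the second:
$$\int_0^T[U]_\ell^2\,dt\lesssim\varepsilon^{\alpha-1}\ell^{2-\alpha}A(\ell),\qquad\int_0^T[n]_\ell^2\,dt\lesssim\varepsilon^{1-\alpha}\ell^\alpha A(\ell).$$
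Together with (17), these prove (16). ∎

The last display also implies
$$\int_0^T[n]_\ell\,dt\lesssim\sqrt{\varepsilon A(\ell)}\le\varepsilon+A(\ell). \tag{18}$$

For a probability density $g$ on $\mathbb T$, write $H(g)=\int g\log g\ge0$.

**Lemma 5.**
$$\Big|H(w(T))-H(w(0))+\int_0^T\!\!\int_{|h|>\ell}B_h(n)\,\nu(dh)\,dt\Big|\lesssim A(\ell).$$

*Proof.* By (13), (7) and (8),
$$\frac d{dt}H(w)=-\int B_h(w)\,\nu(dh)-\iint g_\omega\Delta_{-h}w\,dx\,\nu(dh)+\int\tau\cdot\nabla\log w\,dx .$$
After integration in time, the last two terms are $O(A(\ell))$ by (12) and (14)–(16).

For $|h|\le\ell$, (9) and (10) give $0\le B_h(w)\lesssim[n]_\ell\|\Delta_hw\|_2$. For $|h|>\ell$,
$$B_h(n)-B_h(w)=\int(n-w)\,\Delta_h\big(v_\omega(n)\big)\,dx+\int\big(v_\omega(n)-v_\omega(w)\big)\Delta_{-h}w\,dx,$$
which is $O([n]_\ell\|\Delta_hn\|_2)$ by (14). Estimate (15) controls both regions. ∎

## 5. Comparison with the entropy solution

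**Proposition 6.** For every solution, every $\ell$ as in Section 4, and all $\sigma,\kappa\in(0,1]$,
$$\sup_{t\le T}\|w(t)-\rho(t)\|_1\le\|w(0)-\rho_0\|_1+C\mathcal R,$$
where
$$\mathcal R=m(\sigma)+\frac{A(\ell)}\kappa+\frac{m(\varepsilon)+\kappa+\varepsilon+\varepsilon D(\varepsilon)+A(\ell)}\sigma .$$

*Proof.* We use Kuznetsov's method [18], treating second-order errors in the manner of [19]. One-sided entropies make an upper bound on $w$ unnecessary.

**Step 1: entropies.** For $a\ge0$ and $0\le b\le M+1$, define
$$\eta^b(a)=(b-a)_+,\qquad q^b(a)=f(b)-f(a\wedge b),\qquad p^b(a)=-b\mathbf 1_{a<b},$$
$$P^b_\omega(a)=b\big(v_\omega(b)-v_\omega(a\wedge b)\big),\qquad Q^b_\omega(a)=-\int_a^\infty(b-z)_+v_\omega'(z)\,dz .$$
For $c\in[0,M]$, let $\eta,q,p,P_\omega,Q_\omega$ be their averages over $b\in[c,c+\kappa]$. We write $\eta(a;c)$, and so on, when $c$ matters. Direct computation gives
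$$p=a\eta'-\eta,\qquad P_\omega'=pv_\omega',\qquad Q_\omega'=\eta v_\omega',\qquad q=\eta V+\int\omega P_\omega\,d\omega. \tag{19}$$
The functions $\eta,\eta',p$ are uniformly bounded. Moreover $0\le\eta''\le\kappa^{-1}\mathbf 1_{[0,M+1]}$ and $0\le p'\lesssim\kappa^{-1}$. The functions $P_\omega$ and $Q_\omega$ are Lipschitz in $c$, uniformly in $a,\omega,\kappa$.

Since $p$ is nondecreasing and $v_\omega$ is nonincreasing,
$$p(w)\,\Delta_h\big(v_\omega(w)\big)-\Delta_h\big(P_\omega(w)\big)=\int_{w(x)}^{w(x+h)}\big(p(w(x))-p(z)\big)v_\omega'(z)\,dz\ge0. \tag{20}$$
This is the upwind sign of [2], now available in every direction. In the same way, since $\eta$ is 1-Lipschitz,
$$\big|\eta(w)\,\Delta_h\big(v_\omega(w)\big)-\Delta_h\big(Q_\omega(w)\big)\big|\le\Lambda|\Delta_hw|^2. \tag{21}$$

**Step 2: an approximate entropy inequality.** Let $\varphi\ge0$ be smooth on $\mathbb T$. By (13) and (19),
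$$\frac d{dt}\int\eta(w)\varphi=\int\big[\eta(w)\nabla\varphi+\nabla(p(w)\varphi)\big]\cdot\big(U[w]+\mathcal Kg\big)+\int\tau\cdot\nabla(\eta'(w)\varphi).$$
By (7) and (20),
$$\begin{aligned}\int\nabla(p(w)\varphi)\cdot U[w]\,dx&\le-\iint P_\omega(w)\,\Delta_{-h}\varphi\,dx\,\nu(dh)\\&=\int_0^1\!\!\iint P_\omega(w)\,h\cdot\nabla\varphi(x-sh)\,dx\,\nu(dh)\,ds.\end{aligned}$$
By (21),
$$\eta(w)U[w]=\eta(w)V(w)+\int\omega\,\Delta_h\big(Q_\omega(w)\big)\,k(dh)+O\Big(\int|\Delta_hw|^2k(dh)\Big).$$
For the term $\nabla(p(w)\varphi)\cdot\mathcal Kg$, use (7) and
$$|\Delta_{-h}(p(w)\varphi)|\lesssim\kappa^{-1}\varphi\,|\Delta_{-h}w|+|\Delta_{-h}\varphi| .$$
For the term containing $\tau$, (12) gives $|\nabla\eta'(w)|\lesssim(\kappa\ell)^{-1}$.

Collecting terms and using the last identity in (19), we obtain
$$\frac d{dt}\int\eta(w)\varphi\le\int q(w)\cdot\nabla\varphi+S(c,\varphi)+C\int\big(R_0\varphi+R_1|\nabla\varphi|\big), \tag{22}$$
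where
$$\begin{aligned}S(c,\varphi)&=\iint Q_\omega(w)\,\omega\cdot\Delta_{-h}\nabla\varphi\,dx\,k(dh)+\int_0^1\!\!\iint P_\omega(w)\,h\cdot\Delta_{-sh}\nabla\varphi\,dx\,\nu(dh)\,ds,\\R_0&=\frac1\kappa\Big(\frac{|\tau|}\ell+\int|g_\omega|\,|\Delta_{-h}w|\,\nu(dh)\Big),\\R_1&=|\tau|+\int\big(|g_\omega(x+h)|+|\Delta_hw|^2\big)k(dh)+\int_0^1\!\!\int|g_\omega(x+sh)|\,|h|\,\nu(dh)\,ds .\end{aligned}$$
The functions $R_0$ and $R_1$ do not depend on $c$ or $\varphi$. Lemma 4, (6) and (18) give
$$\|R_0\|_{L^1_{t,x}}\lesssim A(\ell)/\kappa,\qquad\|R_1\|_{L^1_{t,x}}\lesssim\varepsilon+\varepsilon D(\varepsilon)+A(\ell). \tag{23}$$

**Step 3: doubling the variables.** Let $\zeta$ be a smooth probability density on $\mathbb T$, supported within distance $\sigma$ of zero, with $\|\nabla\zeta\|_1\lesssim1/\sigma$. Define
$$J(t,t')=\iint\eta\big(w(t,x);\rho(t',y)\big)\,\zeta(x-y)\,dx\,dy .$$

To advance $t$, apply (22) with $c=\rho(t',y)$ and $\varphi=\zeta(\cdot-y)$, and integrate in $y$. In the term $S$, a translation in $y$ moves the difference from $\nabla\zeta$ onto $P_\omega(w(t,x);\rho(t',y))$ or $Q_\omega(w(t,x);\rho(t',y))$. These functions are Lipschitz in $c$, and $|h|\le\varepsilon$. Therefore
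$$\Big|\int S\big(\rho(t',y),\zeta(\cdot-y)\big)\,dy\Big|\lesssim\frac{m(\varepsilon)}\sigma .$$

To advance $t'$, note that $\eta(a;c)=\kappa^{-1}\int_0^\kappa(c-(a-s))_+\,ds$. By (5), this is an entropy for $\rho$ with flux
$$\tilde q(a;c)=\kappa^{-1}\int_0^\kappa\big(f(c)-f(c\wedge(a-s))\big)\,ds .$$
Both $q(a;c)$ and $\tilde q(a;c)$ are within $C\kappa$ of $f(c)-f(c\wedge a)$, uniformly in $a\ge0$.

Now advance $t$ and $t'$ alternately along a partition of a time interval, and let the mesh tend to zero. Since $w$ and $\rho$ are continuous in $L^1$, the two flux terms converge to the space-time integral of $(q-\tilde q)\cdot\nabla\zeta(x-y)$. Hence
$$J(t,t)-J(0,0)\le C\Big(\|R_0\|_{L^1_{t,x}}+\frac{\kappa+m(\varepsilon)+\|R_1\|_{L^1_{t,x}}}\sigma\Big).$$
Since $w$ and $\rho$ have equal mass,
$$\|w(t)-\rho(t)\|_1=2\int(\rho-w)_+\le2J(t,t)+2m(\sigma).$$
Similarly, $2J(0,0)\le\|w(0)-\rho_0\|_1+2m(\sigma)+2\kappa$. The result follows from (23). ∎

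We have $W_1(\mu,w)\lesssim\ell$ and $\|w(0)-\rho_0\|_1\le\|n(0)-\rho_0\|_1+Cm(\varepsilon)$. With (14) and (18), Proposition 6 therefore gives, for every particle trajectory,
$$\mathcal E\lesssim\|n(0)-\rho_0\|_1+\mathcal R. \tag{24}$$

## 6. Proof of Theorem 1

It remains to bound $D(\varepsilon)$ and to find a scale at which $A$ is small. We use the entropy of the $N$-particle law, as is done for stochastic systems in [20]. Here the dissipation comes from the Jacobian of the deterministic flow.

Let $F_t$ be the density of the configuration at time $t$, and put
$$\mathcal H(t)=\frac1N\int_{\mathbb T^N} F_t\log F_t .$$
Since $\mathbb T^N$ has volume one, $\mathcal H(t)\ge0$.

**Lemma 7.** If $N\delta^{d+1}\ge1$ and $\mathcal H(0)<\infty$, then
$$\Big|\mathcal H(T)-\mathcal H(0)+\mathbb E\int_0^T\!\!\int B_h(n)\,\nu(dh)\,dt\Big|\lesssim(\delta/\varepsilon)^{1-\alpha}.$$
Consequently, $\mathbb ED(\varepsilon)\lesssim1+\mathcal H(0)$.

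*Proof.* Write $u(y;X)$ for the velocity field generated by $X=(x_1,\dots,x_N)$. The vector field of (3) is $\mathbf u(X)=(u(x_i;X))_{i\le N}$. Liouville's formula, valid almost everywhere for Lipschitz fields, gives
$$\mathcal H(T)-\mathcal H(0)=-\frac1N\,\mathbb E\int_0^T(\operatorname{div}\mathbf u)(X(t))\,dt .$$
The derivative of $u(x_i;X)$ in $x_i$ has two parts, one from each argument. They can be separated because $\nabla_yu$ is continuous in $(y,X)$.

By (8), the first argument contributes to $N^{-1}\operatorname{div}\mathbf u$ the amount
$$\int\operatorname{div}u\,d\mu=-\int\nabla n\cdot U[n]\,dx=\int B_h(n)\,\nu(dh).$$

The second argument describes the action of a particle on itself. Let $G$ be the periodization of $\phi_\delta*|\nabla\phi_\delta|$. Then $G(h)\lesssim\delta^{-d-1}e^{-|h|/(C\delta)}$ for $|h|\le\frac12$. Moving $x_i$ changes $u(y;X)$, at the frozen point $y=x_i$, at a rate of at most
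$$\frac\Lambda N\int G(h)\,k(dh)\lesssim\frac1{N\delta^{d+1}}\int_0^1e^{-\varepsilon s/(C\delta)}s^{-\alpha}\,ds\lesssim(\delta/\varepsilon)^{1-\alpha}.$$
This proves the first assertion. The second follows from Lemma 3 and $\mathcal H(T)\ge0$. ∎

### Part (a)

By Lemma 7, $\mathbb ED(\varepsilon)$ is bounded along the sequence. By (11), there is a deterministic $\ell\in[\delta,\varepsilon/2]$ with
$$\mathbb EA(\ell)\le\frac{2\,\mathbb ED(\varepsilon)}{\alpha\log(\varepsilon/(2\delta))}\longrightarrow0 .$$
Take expectations in (24). Let $N\to\infty$, then $\kappa\to0$, then $\sigma\to0$. This gives $\mathbb E\mathcal E\to0$.

For independent positions with law $\rho_0$, we have $\mathcal H(0)=H(\rho_0)$. A variance computation gives
$$\mathbb E\|n(0)-\rho_0\|_1\lesssim m(\delta)+(N\delta^d)^{-1/2}\le m(\delta)+\delta^{1/2}. \tag{25}$$
So both hypotheses hold in this case. ∎

### Part (b)

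Let $\delta\le\ell\le\varepsilon/2$. Subtract the balance in Lemma 5 from that in Lemma 7. Only the dissipation at scales below $\ell$ remains, and Lemma 3 gives
$$\begin{aligned}C^{-1}\mathbb ED(\ell)\le{}&\big[\mathcal H(0)-\mathbb EH(w(0))\big]+\big[\mathbb EH(w(T))-\mathcal H(T)\big]\\&+C\,\mathbb EA(\ell)+C(\delta/\varepsilon)^{1-\alpha}.\end{aligned} \tag{26}$$

**The first bracket.** By Jensen's inequality, it is at most $H(\rho_0)-H(\psi*\rho_0)$. The function $z\log z$ is $\frac12$-Hölder on $[0,M]$, and $\rho_0\in BV$. So this difference is at most $C\ell^{1/2}$.

**The second bracket.** Divide $\mathbb T$ into $K=j^d$ equal cubes. Let $\varpi$ be the histogram density of $\mu(T)$ on this partition.

Under Lebesgue measure on $\mathbb T^N$, the multinomial formula shows that each histogram $\varpi$ has probability at most $e^{-NH(\varpi)}$. The number of histograms is at most $\binom{N+K}K\le(3(1+N/K))^K$. Gibbs' inequality therefore gives
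$$\mathbb EH(\varpi)\le\mathcal H(T)+\frac1N\log\int_{\mathbb T^N}e^{NH(\varpi)}\,dX\le\mathcal H(T)+\frac KN\log\big(3(1+N/K)\big).$$
By (12), $\log w$ is $\ell^{-1}$-Lipschitz. Also $W_1(\mu(T),\varpi)\le\sqrt d/j$. Convexity of $H$ then gives
$$H(w(T))\le H(\psi*\varpi)+\int\log w(T)\;\psi*(\mu(T)-\varpi)\,dx\le H(\varpi)+\frac{\sqrt d}{j\ell}.$$
Choose $j=\lceil\ell^{-1-1/(d+2)}\rceil$. Since $N\ge\ell^{-d-1}$, we have $K/N\lesssim\ell^{2/(d+2)}$. Thus the second bracket is at most $C\ell^{1/(d+2)}$.

**Decay across scales.** Put $\theta_1=\min(1-\alpha,\frac1{d+2})$. Inequality (26) now reads
$$\mathbb ED(\ell)\le C_1\,\mathbb EA(\ell)+C(\ell/\varepsilon)^{\theta_1}\qquad(\delta\le\ell\le\varepsilon/2).$$
We conclude by a hole-filling argument. Let $Y(\ell)=\mathbb E[D(\ell)+A(\ell)]$, and choose
$$0<\theta_0<\min\Big(\theta_1,\frac\alpha{2(1+C_1)}\Big).$$
When we differentiate $D+A$, the two terms $e(\ell)$ cancel. Hence
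$$\ell\,Y'(\ell)=\frac\alpha2\,\mathbb EA(\ell)\ge\theta_0Y(\ell)-C(\ell/\varepsilon)^{\theta_1}.$$
Also $Y(\varepsilon/2)\le\mathbb ED(\varepsilon)\lesssim1$. Integrating $(\ell^{-\theta_0}Y)'$ from $\delta$ to $\varepsilon/2$ gives
$$\mathbb EA(\delta)\le Y(\delta)\lesssim(\delta/\varepsilon)^{\theta_0}.$$

Finally, take
$$\ell=\delta,\qquad\theta=\theta_0/3,\qquad\sigma=\max\big(\varepsilon^{1/2},(\delta/\varepsilon)^\theta\big),\qquad\kappa=\sigma^2 .$$
Then $\mathbb E\mathcal R\lesssim\sigma$, and (24) and (25) prove (b). ∎

### Part (c)

The velocity field generated by any probability measure has Lipschitz constant at most $C\delta^{-d-1}$. The fields generated by $\mu$ and $\mu'$ differ uniformly by at most $C\delta^{-d-1}W_1(\mu,\mu')$. Transport an optimal initial coupling by the two flows and apply Gronwall's lemma. This gives Dobrushin's estimate [21]:
$$\sup_{t\le T}W_1(\mu(t),\mu'(t))\le e^{C\delta^{-d-1}}W_1(\mu(0),\mu'(0)).$$
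Take for $\mu'$ the system of $N'$ particles sampled independently from $\rho_0$, with the same $\varepsilon$ and $\delta$. Apply (b) to $\mu'$, take expectations, and let $N'\to\infty$. ∎

## 7. Proof of Theorem 2

For fixed $\varepsilon$, the quantity $1+D(\varepsilon)$ is comparable to $\|n\|^2_{L^2(0,T;H^{\alpha/2})}$. Here, and in the existence proof, bounds may depend on $\varepsilon$.

**Existence.** Let $N\to\infty$ with $\delta=N^{-1/(d+1)}$. By Lemma 7, (25) and Markov's inequality, we can choose initial configurations for which $D(\varepsilon)$ is bounded and $n_N(0)\to\rho_0$ in $L^1$. Since
$$\int|u_N|\,d\mu_N\le\int|U[n_N]|\,n_N\,dx\lesssim1+\|n_N\|_2^2,$$
the derivatives $\partial_tn_N$ are bounded in $L^1(0,T;H^{-d-2})$.

By the Aubin–Lions–Simon lemma [22], a sequence bounded in $L^2(0,T;H^{\alpha/2})$ with this bound on its time derivatives is precompact in $L^2_{t,x}$. Along a subsequence, $n_N\to n$ and $U[n_N]\to U[n]$ in $L^2_{t,x}$.

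For a smooth test function $\varphi$,
$$\int\nabla\varphi\cdot u_N\,d\mu_N=\int U[n_N]\cdot\phi_\delta*(\mu_N\nabla\varphi)\,dx .$$
The last factor is bounded pointwise by $\|\nabla\varphi\|_\infty n_N$, and it differs from $n_N\nabla\varphi$ by $O(\delta)$ in $L^1$. So it converges weakly in $L^2_{t,x}$ to $n\nabla\varphi$. Hence $n$ solves (4).

**Convergence.** Let $n$ be any solution in the stated class, and apply Sections 3–5 with $\delta=0$. Since $D(\varepsilon)<\infty$, dominated convergence gives $A(\ell)\to0$ as $\ell\to0$.

Pass to this limit in Lemma 5, using $H(w(0))\le H(\rho_0)$ and the weak lower semicontinuity of entropy. With Lemma 3, this gives
$$C^{-1}D(\varepsilon)+H(n(T))\le H(\rho_0), \tag{27}$$
where $C$ is independent of $\varepsilon$. The same argument at earlier times shows that every $n(t)$ is a density.

In Proposition 6, let $\ell\to0$ and then $\kappa\to0$. We obtain
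$$\sup_{t\le T}\|n(t)-\rho(t)\|_1\lesssim m(\sigma)+\frac{m(\varepsilon)+\varepsilon}\sigma .$$
Letting $\varepsilon\to0$ and then $\sigma\to0$ proves convergence. For BV data, take $\sigma=\varepsilon^{1/2}$.

**Optimality.** Take $v_\omega(a)=-a$, so that $V=0$ and $\rho(t)=\rho_0$. Let $\rho_0$ equal $\frac12$ on $\{0<x_1<\frac12\}$ and $\frac32$ on the other half of the torus. Put $E=\sup_t\|n(t)-\rho_0\|_1$. By (27) and convexity,
$$D(\varepsilon)\lesssim\int(\rho_0-n(T))\log\rho_0\,dx\lesssim E .$$

For $\varepsilon\le r\le1$, the monotonicity of $[n]_r/r$ gives
$$D(\varepsilon)\gtrsim\varepsilon r^{-2}\int_0^T[n]_r^2\,dt .$$
Moreover, $[\rho_0]_r\gtrsim\sqrt r$, and by (10),
$$C[n]_r\ge[n\wedge2]_r\ge[\rho_0]_r-\sqrt{2E}.$$
Choose $r=C'(E+\varepsilon)$ with $C'$ large. If $r\le1$, these estimates give $E(E+\varepsilon)\gtrsim\varepsilon$. If $r>1$, then $E+\varepsilon\gtrsim1$. In both cases $E\gtrsim\varepsilon^{1/2}$ for small $\varepsilon$. ∎
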